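\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\overline F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ed}{\hat e}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\setlist[enumerate]{label={\rm(\alph*)},itemsep=2pt}

\begin{document}

\title[Busemann functions beyond the planar CGM]{Strong existence, uniqueness, and non-uniqueness of Busemann functions beyond the planar corner growth model}
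\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the planar i.i.d.\ corner growth model, a forward measurable Busemann function is determined by its tilt. We show that this is false in all sufficiently high dimensions: for critical Bernoulli weights, uncountably many such functions share one tilt, and Busemann geodesics can fail to coalesce. In the other direction, we prove strong existence and uniqueness in every dimension for a class of heavy-tailed weights, with no hypothesis on the limit shape or on coalescence. We also prove that Busemann geodesics coalesce in every dimension when the weights are long-tailed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \emph{directed last-passage percolation} (LPP), or the \emph{corner growth model}, each site of $\Z^d$ carries a random weight, and one studies the heaviest paths with steps $e_1,\dots,e_d$. These paths are called geodesics. The main tool for describing semi-infinite geodesics is the \emph{generalized Busemann function}, a solution of the dynamic programming equation whose increments are jointly stationary with the weights. The negative of its mean gradient is its \emph{tilt}.

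Following Damron and Hanson \cite{DH}, such functions are obtained as weak limits on an enlarged probability space. Groathouse, Janjigian, and Rassoul-Agha \cite{GJR} carried this out in all dimensions. Two questions then arise. Is the limit a function of the weights (\emph{strong existence})? Must two such functions with the same tilt agree (\emph{strong uniqueness})?

Both questions are well understood in the plane. Newman \cite{New} studied Busemann functions under a curvature hypothesis, and Ahlberg and Hoffman \cite{AH} gave unconditional answers for first-passage percolation. Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS} answered both questions affirmatively for planar i.i.d.\ LPP with $2+\e$ moments, among Busemann functions with coalescing geodesics. This class includes all forward measurable Busemann functions. The same authors later treated planar polymers \cite{JRS-DLR}. Adapting \cite{OAI}, they also proved that the planar shape function is differentiable when the upper tail has more than four moments \cite{JRS-diff}, and they used this to describe all semi-infinite geodesics \cite{JRS-geo}.

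The uniqueness arguments in these works use the ordering of planar paths and the Licea--Newman coalescence argument \cite{LN}. Strong existence and uniqueness outside the plane are recorded as open in \cite{JRS}, and so is coalescence in high dimensions in \cite{JRS-DLR}. The closest results we know of for $d\ge3$ are those of Alexander \cite{Ale23} on geodesics in first-passage percolation, which rest on unproven hypotheses.

We show that the answers depend on the weight distribution.
\begin{itemize}
\item The planar theorem does not extend to all dimensions. For large $d$ and critical Bernoulli weights, strong uniqueness and coalescence both fail (Theorem \ref{thm:counter}).
\item It does extend to all dimensions for sufficiently heavy tails (Theorem \ref{thm:unique}). For example, let $\P(\w_0>t)\asymp t^{-a}$. If $d<a<d+1$, then strong existence and uniqueness hold in every interior direction, and the shape function is differentiable. If $d<a<(3d+1)/2$, they hold in almost every direction.
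\item Coalescence holds in all dimensions for all long-tailed weights in our setting, such as Pareto, log-normal, and stretched exponential weights (Theorem \ref{thm:coal}).
\end{itemize}

Several ideas come from earlier work. The counterexample transfers to the lattice a phenomenon found by Bramson \cite{Bra} for branching random walk: at criticality, the distance reachable at cost $k$ is doubly exponential in $k$, with a random rate. This requires mean-field estimates for oriented percolation. For bond models such estimates are known from the lace expansion \cite{NY,HHS}. We prove the ones we need for the site model directly, by a bootstrap in the spirit of Duminil-Copin and Panis \cite{DP} combined with the $\ell^2$-flattening of Bourgain and Gamburd \cite{BG}. The positive results rest on the observation that one large weight can attract the geodesics of two Busemann functions at once. To show that this happens, we use Alexander's convex hull method \cite{Ale97} and an exponential inequality of the type studied by Maurey \cite{Mau} and Talagrand \cite{Tal}.

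\subsection{Outline}
Section \ref{sec:set} describes the model and Section \ref{sec:main} states the results. The positive results are proved in Section \ref{sec:pos} and the counterexample in Section \ref{sec:neg}. These two sections are independent of each other. Appendix \ref{app} proves three technical lemmas.

\subsection{Notation and conventions}
Put $\ed=e_1+\dots+e_d$. The \emph{level} of $x$ is $\ell(x)=x\cdot\ed$, and $|x|$ is the $\ell^1$ norm. Vectors are ordered coordinatewise. The set of directions is $\U=\{\xi\in\R_+^d:|\xi|=1\}$, with relative interior $\ri\U$. The tail of the weights is $\F(t)=\P(\w_0>t)$. Constants $c,C\in(0,\infty)$ may change from line to line.

\section{Setting and past results}\label{sec:set}

\subsection{Last-passage percolation}
Let $d\ge2$. We assume throughout that
\begin{equation}\label{iid}
(\w_x)_{x\in\Z^d}\text{ are i.i.d., bounded below, and }\E|\w_0|^{d+\e}<\infty\text{ for some }\e>0.
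\end{equation}
Adding a constant to the weights does not affect our hypotheses or conclusions, so in proofs we take $\w_x\ge0$. The \emph{canonical space} is $\Omega=\R^{\Z^d}$ with the law of the weights and the shifts $(T_z\w)_x=\w_{x+z}$.

All paths have steps in $\{e_1,\dots,e_d\}$. The weight $W(\pi)$ of a finite path is the sum of $\w_v$ over its sites other than the last. For $x\le y$, the passage time $L_{x,y}$ is the maximal weight of a path from $x$ to $y$, and a maximizer is a \emph{geodesic}.

\subsection{Limit shape}
By \cite{Mar}, there is a continuous, concave, symmetric, $1$-homogeneous function $g$ on $\R_+^d$ such that $n^{-1}L_{0,nx}\to g(x)$ in $L^1$ for $x\in\Z_+^d$, and
\begin{equation}\label{shape}
n^{-1}\max_{x\in\Z^d_+,\,|x|=n}|L_{0,x}-g(x)|\longrightarrow0\quad\text{almost surely.}
\end{equation}
Since $0\le L_{0,x}\le L_{0,n\ed}$ here, \eqref{shape} also holds in $L^1$. Superadditivity gives $\E L_{0,x}\le g(x)$. The superdifferential at $\xi\in\U$ is
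\[\partial g(\xi)=\{m\in\R^d: m\cdot\xi=g(\xi)\text{ and }m\cdot\zeta\ge g(\zeta)\text{ for all }\zeta\in\R_+^d\}.\]
For $\D\subset\U$ we write $\partial g(\D)=\bigcup_{\xi\in\D}\partial g(\xi)$.

\subsection{Generalized Busemann functions}
Consider a standard Borel probability space with a measure-preserving $\Z^d$-action $T$, carrying weights that satisfy \eqref{iid} and $\w_x\circ T_z=\w_{x+z}$. We keep the symbol $\P$ for its measure and let $\mathcal I$ be the invariant $\sigma$-algebra.

\begin{definition}
A \emph{generalized Busemann function} is a family of integrable random variables $B(x,y)$, $x,y\in\Z^d$, such that almost surely, for all $x,y,z$,
\[B(x,y)\circ T_z=B(x+z,y+z),\qquad B(x,y)+B(y,z)=B(x,z),\qquad \min_iB(x,x+e_i)=\w_x.\]
The last identity is called \emph{recovery}. The \emph{mean vector} $m(B)$ has coordinates $\E[B(0,e_i)\mid\mathcal I]$, and the tilt is $-m(B)$. We call $B$ \emph{forward measurable} if $(B(x,y))_{x,y\ge0}$ is almost surely a function of $(\w_x)_{x\ge0}$.
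\end{definition}

The law of the weights is ergodic. Hence, in almost every ergodic component of $\P$, the weights have the same law, $B$ is a generalized Busemann function, and $m(B)$ is constant.

A \emph{$B$-geodesic} is a path whose steps $(v,v')$ all satisfy $B(v,v')=\w_v$. Every path $\pi$ from $x$ to $y$ has $W(\pi)\le B(x,y)$, with equality exactly when it is a $B$-geodesic. We use this in the following form. Fix a level $n>\ell(x)$ and a site $y_0$ on it. To a path $\pi$ from $x$ to a site $y$ on level $n$ assign the \emph{value}
\begin{equation}\label{value}
W(\pi)+B(y,y_0).
\end{equation}
The maximal value is $B(x,y_0)$, and the maximizers are the $B$-geodesics.

Let $\gamma^x$ be the semi-infinite $B$-geodesic from $x$ that always takes the permitted step of smallest index. Two such paths stay together once they meet. We say that $B$ has \emph{coalescing geodesics} if almost surely $\gamma^x$ and $\gamma^y$ meet for all $x,y$.

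The following facts belong to the known weak theory; see \cite{DH,GJR}. A short proof in our setting is given in Appendix \ref{app}.

\begin{lemma}\label{lm:weak}
Let $\xi\in\ri\U$ and $m\in\partial g(\xi)$.
\begin{enumerate}
\item Every generalized Busemann function satisfies $m(B)\in\partial g(\U)$ almost surely.
\item If $\E\, m(B)\le m$, then $\E\, m(B)=m$, and $m(B)\in\partial g(\xi)$ almost surely.
\item Some space supports a generalized Busemann function with $\E\, m(B)=m$.
\end{enumerate}
\end{lemma}

\section{Main results}\label{sec:main}

\subsection{Failure in high dimensions}
For $d=2$, it is proved in \cite{JRS} that forward measurable generalized Busemann functions have coalescing geodesics, and that two of them with the same tilt are equal. Both statements fail for large $d$.

\begin{theorem}\label{thm:counter}
For every sufficiently large $d$ there is $p\in(0,1)$ such that the following hold for Bernoulli$(p)$ weights.
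\begin{enumerate}
\item There are forward measurable generalized Busemann functions $B^\alpha$, $\alpha\in[0,1)$, on $\Omega$, all with mean vector $\ed\in\partial g(\ed/d)$, such that $\P(B^\alpha=B^{\alpha'})=0$ for $\alpha\ne\alpha'$.
\item An extension of $\Omega$ supports a generalized Busemann function that has deterministic tilt and is not a function of the weights.
\item There is a forward measurable generalized Busemann function $B$ with mean vector $\ed$ and the following property. Almost surely there is an infinite set of sites such that $B$-geodesics started at distinct sites of the set never meet.
\end{enumerate}
\end{theorem}

\subsection{Strong existence and uniqueness}
For the next result we assume that the tail is doubling:
\begin{equation}\label{doubling}
\F(2t)\ge c\,\F(t)>0\quad\text{for all }t\ge0.
\end{equation}
We consider two cases, each with a set of directions $\D$.
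\begin{itemize}
\item[(I)] $\E|\w_0|^q=\infty$ for some $q<d+1$, and $\D=\U$.
\item[(II)] $\E|\w_0|^q=\infty$ for some $q<(3d+1)/2$, and $\D$ is the set of $\xi\in\ri\U$ at which $g$ has a second-order Taylor expansion.
\end{itemize}
In case (II), $\D$ has full Lebesgue measure in $\U$, by Alexandrov's theorem and homogeneity.

\begin{theorem}\label{thm:unique}
Let $d\ge2$. Assume \eqref{doubling} and either {\rm(I)} or {\rm(II)}.
\begin{enumerate}
\item Let $B$ and $B'$ be generalized Busemann functions on the same space. Almost surely, if $m(B)=m(B')\in\partial g(\D)$, then $B=B'$.
\item Let $\xi\in\D\cap\ri\U$. Then $g$ is differentiable at $\xi$, and $\Omega$ supports a forward measurable generalized Busemann function $B^\xi$ with mean vector $\nabla g(\xi)$.
\item Almost surely, for each finite $S\subset\Z^d$, all semi-infinite $B^\xi$-geodesics started in $S$ pass through a common site.
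\item For all $x,y$, the map $\xi\mapsto B^\xi(x,y)$ is continuous from $\D\cap\ri\U$ into $L^1$.
\end{enumerate}
\end{theorem}

Thus any generalized Busemann function with mean vector $\nabla g(\xi)$, on any space, equals $B^\xi(\w)$. In case (I), part (a) covers every possible tilt, by Lemma \ref{lm:weak}(a). The differentiability in case (I) falls outside the moment range of \cite{JRS-diff} even when $d=2$.

\subsection{Coalescence}

\begin{theorem}\label{thm:coal}
Let $d\ge2$ and suppose the weights are long-tailed, that is, $\F>0$ and $\F(t+1)/\F(t)\to1$ as $t\to\infty$. Then every generalized Busemann function has coalescing geodesics.
\end{theorem}

\begin{remark}
These results do not classify all weight distributions. For $d\ge3$, uniqueness remains open for exponential weights and for polynomial tails lighter than those in (II). We also do not know whether, for general weights, two Busemann functions that are both assumed to have coalescing geodesics can share a tilt without being equal.
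\end{remark}

\section{Strong existence, uniqueness, and coalescence}\label{sec:pos}

\subsection{Backward independence}
We will change one weight while keeping the Busemann functions ahead of it fixed. The independence needed for this turns out to follow from stationarity.

\begin{lemma}\label{lm:indep}
Let $B,B'$ be generalized Busemann functions on the same space, $u\in\R^d_+\setminus\{0\}$, and $n\in\R$. Then $(\w_x:u\cdot x<n)$ is independent of $(B(x,y),B'(x,y):u\cdot x\ge n,\ u\cdot y\ge n)$.
\end{lemma}

\begin{proof}
Order $\Z^d$ by the value of $u\cdot x$, breaking ties lexicographically. This total order $\prec$ is translation invariant, and $0\prec e_i$ for each $i$. We show that $\w_0$ is independent of $(B(x,y),B'(x,y):x,y\succ0)$. By recovery, this family determines $(\w_x:x\succ0)$. The lemma then follows by removing sites from a finite subset of $\{u\cdot x<n\}$ in increasing order.

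Let $f$ be a bounded Lipschitz function of finitely many members of the family, and let $A$ be a Borel set. The covariance $\kappa=\Cov(\one_A(\w_x),f\circ T_x)$ does not depend on $x$. We must show that $\kappa=0$.

Let $Q=\{0,\dots,N-1\}^d$, and let $\partial Q$ consist of the sites $x+e_i\notin Q$ with $x\in Q$. Put
\[Y=\bigl(\lfloor NB(0,y)\rfloor,\lfloor NB'(0,y)\rfloor\bigr)_{y\in\partial Q}.\]
Each entry is an integer with first absolute moment at most $CN^2$, so the entropy satisfies $H(Y)\le CN^{d-1}\log N$. Let $Y_x=(Y,(\w_v:v\in Q,\,v\succ x))$. By independence of the weights and the chain rule for mutual information,
\[\sum_{x\in Q}I(\w_x;Y_x)=I\bigl((\w_x)_{x\in Q};Y\bigr)\le H(Y).\]
So some $x\in[N/4,3N/4]^d$ has $I(\w_x;Y_x)\le CN^{-1}\log N$.

For $v\in Q$, the number $-B(0,v)$ is the maximum of $W(\pi)-B(0,y)$ over paths $\pi$ from $v$ stopped at their first site $y\in\partial Q$. If $v\succ x$, then $Y_x$ determines this number up to an error $1/N$, and likewise for $B'$. Hence for large $N$, $f\circ T_x$ is within $C/N$ of a bounded function of $Y_x$. Pinsker's inequality gives $|\kappa|\le C/N+C(N^{-1}\log N)^{1/2}\to0$.
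\end{proof}

\subsection{Coalescence}

\begin{proof}[Proof of Theorem \ref{thm:coal}]
Coalescence is transitive, so it suffices to treat $y\le x$. Fix $\e\in(0,1)$, $t>0$, and $n>\ell(x)$. Let $Q(u)=\inf\{w:\F(w)\le u\}$. Since $\F(Q(u)-1)>u$ and the weights are long-tailed, there is $u_0\in(0,1)$ such that
\begin{equation}\label{quantile}
Q((1-\e)u)>Q(u)+t\quad\text{for }0<u\le u_0.
\end{equation}
Condition on the restriction of $B$ to level $n$. By Lemma \ref{lm:indep}, we may represent the weights at the finitely many sites $v\ge y$ below level $n$ as $Q(U_v)$, with $U_v$ independent and uniform on $(0,1)$. By \eqref{value}, the vector $U$ determines $B(y,x)$ and the paths $\gamma^x,\gamma^y$ up to level $n$. These paths are the lexicographically first maximizers.

If a weight on $\gamma^x$ is increased, the new maximizers from $x$ are the old ones that pass through that site. So $\gamma^x$ does not change. Consequently, given the variables off a path $\pi$, the event that $\gamma^x$ follows $\pi$ is decreasing in the variables $U_v$ on $\pi$. Applying Harris's inequality and summing over $\pi$ gives
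\[\P(U_v>u_0\text{ for all }v\in\gamma^x\text{ below level }n)\le(1-u_0)^{n-\ell(x)}.\]

Let $G$ be the set of $U$ for which $B(y,x)-L_{y,x}\le t$ and $\gamma^x$ has a site $z$ below level $n$ with $U_z\le u_0$. Define a map on $G$ by taking the first such $z$ and replacing $U_z$ with $(1-\e)U_z$. This changes neither $\gamma^x$ nor $z$. The map is therefore injective, and its image has measure $(1-\e)$ times that of $G$.

Before the change, a geodesic from $y$ to $x$ followed by $\gamma^x$ had value within $t$ of the maximum. By \eqref{quantile}, it now beats every path that avoids $z$. So $z\in\gamma^x\cap\gamma^y$ on the image of $G$. Removing the conditioning,
\[\P(\gamma^x\text{ meets }\gamma^y)\ge(1-\e)\bigl[\P(B(y,x)-L_{y,x}\le t)-(1-u_0)^{n-\ell(x)}\bigr].\]
Let $n\to\infty$, then $t\to\infty$ and $\e\to0$.
\end{proof}

\subsection{A criterion for uniqueness}
For $m\in\partial g(\U)$ define
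\[\delta(x)=m\cdot x-g(x)\quad(x\in\R^d_+),\qquad\Delta(x)=m\cdot x-\E L_{0,x}\quad(x\in\Z_+^d).\]
Both functions are subadditive, $\delta$ is homogeneous, and $0\le\delta\le\Delta$. The criterion is
\begin{equation}\label{crit}
\sum_{z\in\Z^d_+}\F(\Delta(z))=\infty.
\end{equation}

\begin{proposition}\label{pr:crit}
Assume \eqref{doubling}. Let $B,B'$ be generalized Busemann functions on an ergodic space. Suppose that $m=\frac12(m(B)+m(B'))$ lies in $\partial g(\U)$ and satisfies \eqref{crit}. Then almost surely, for each finite $S$, all semi-infinite $B$-geodesics and $B'$-geodesics started in $S$ pass through a common site. Moreover, $B=B'$ almost surely.
\end{proposition}

\begin{proof}
Let $A_S$ be the event that such a site exists. We claim that $\P(A_S)\ge1/4$. By translation we may assume $S\subset-\Z_+^d$.

Fix $z\in\Z^d_+$ and use the values \eqref{value} with $n=\ell(z)+1$ and $y_0=z+e_1$. For $x\in S$, let $M_0$ be the best value of a path from $x$ that avoids $z$. Let $M_1+\w_z$ be the best value of a path from $x$ through $z$. Then
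\[M_0\le B(x,y_0)\qquad\text{and}\qquad M_1+\w_z=L_{x,z}+B(z,y_0).\]
Since $L_{x,z}\ge L_{0,z}$, it follows that
\[M_0-M_1\le B(x,0)+\bigl(B(0,z)-L_{0,z}\bigr)+\w_z.\]
The three terms on the right are nonnegative. Let $D_z$ be the maximum of $(M_0-M_1)^+$ over $x\in S$ and over the two Busemann functions. Then $\E D_z\le2\Delta(z)+C_S$, with $C_S>0$ independent of $z$. By Lemma \ref{lm:indep}, $D_z$ is independent of $\w_z$. If $\w_z>D_z$, then all the geodesics in question pass through $z$.

Put $t_z=4\Delta(z)+2C_S$ and $E_z=\{D_z\le t_z<\w_z\}\subset A_S$. Markov's inequality and independence give
\[\tfrac12\F(t_z)\le\P(E_z)\le\F(t_z),\qquad\P(E_z\cap E_{z'})\le\F(t_z)\F(t_{z'})\quad(z\ne z').\]
By \eqref{doubling} and \eqref{crit}, $\sum_z\F(t_z)=\infty$. The second moment inequality now gives $\P(\bigcup_zE_z)\ge1/4$, as claimed.

The events $A_S$ decrease as $S$ grows. Their intersection is shift-invariant and has probability at least $1/4$, so it has probability one. Finally, if $z$ is a common site for $S=\{x,y\}$, then $B(x,y)=L_{x,z}-L_{y,z}=B'(x,y)$.
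\end{proof}

\subsection{Verification of the criterion}
We argue by contradiction. If \eqref{crit} fails, geodesics collect few large weights. Then $\Delta$ obeys nearly the same bound as for bounded weights, and this bound forces \eqref{crit}. The following inequality, proved in Appendix \ref{app}, is our only concentration estimate.

\begin{lemma}\label{lm:prod}
Let $X_1,\dots,X_N$ be independent, nonnegative, and integrable. For any nonempty family $\Pi$ of subsets of $\{1,\dots,N\}$,
\[\E\max_{\pi\in\Pi}\prod_{v\in\pi}(1+X_v)\le\exp\Bigl(\E\max_{\pi\in\Pi}\sum_{v\in\pi}X_v\Bigr).\]
\end{lemma}

\begin{proposition}\label{pr:rate}
Assume \eqref{doubling}, and suppose \eqref{crit} fails for some $m\in\partial g(\U)$. Then for each $\e>0$ there is $C$ such that
\[\Delta(x)\le C|x|^\e\bigl(\delta(x)+|x|^{1/2}\bigr)\quad\text{for all }x\in\Z_+^d.\]
\end{proposition}

\begin{proof}
\emph{Step 1: exponential moments.} For $s\ge1$ let $\phi_s(w)=\min(w,w^2/s)$. For a path $\pi$ from $x$ to $y$ put
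\[W_s(\pi)=\sum_{v\in\pi\setminus\{y\}}\bigl(\w_v-\phi_s(\w_v)\bigr)-m\cdot(y-x),\]
and let $Z_{x,y}$ be the maximum of $e^{W_s(\pi)/s}$ over such paths. The function $w-\phi_s(w)$ lies between $0$ and $s\log(1+w/s)$, and it vanishes for $w>s$. Lemma \ref{lm:prod} therefore gives
\begin{equation}\label{EZ}
\E Z_{x,y}\le e^{-\Delta(y-x)/s},\qquad\E\bigl[\one\{\w_x>s\}Z_{x,y}\bigr]\le\F(s)\,e^{-\Delta(y-x)/s}.
\end{equation}
The variable $Z_{x,y}$ depends only on the weights at levels in $[\ell(x),\ell(y))$.

Let $\Sigma(s)=\sum_{z\ge0}e^{-\Delta(z)/s}$. By \eqref{doubling}, $\F(s)e^{-t/s}\le C\F(t)$ for all $s\ge1$ and $t\ge0$. Since \eqref{crit} fails, $\Sigma(s)$ is finite, and $\F(s)\Sigma(s)\to0$ by dominated convergence. Thus
\[A(s)=-\log\bigl(2\F(s)\Sigma(s)\bigr)\longrightarrow\infty\quad\text{as }s\to\infty.\]

\emph{Step 2: large weights on geodesics.} Fix $x\in\Z_+^d\setminus\{0\}$ and an integer $r\ge1$, and put $\delta_0=\delta(x)/|x|$. The constants below depend on neither $x$ nor $r$. For $N$ a multiple of $r$, let $\pi^N$ be the lexicographically first geodesic from $0$ to $Nx$. Let $\nu_N$ be the expected empirical distribution of the $N|x|$ weights it collects. Let $\lambda_N$ be the expected empirical distribution of its increments between levels $0,r,2r,\dots,N|x|$.

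Choose $\beta\in(0,1)$ so that the weights $\w_v^{1+\beta}$ still satisfy \eqref{iid}. Their shape function is bounded on $\U$, so $\int w^{1+\beta}\,d\nu_N\le C_0$. Along a subsequence, $\nu_N\to\nu$ weakly and $\lambda_N\to\lambda$. Put $\Phi(s)=\int\phi_s\,d\nu$ and $b(s)=s\,\nu(s,\infty)$. Then $b(s)\le\min(s,C_0s^{-\beta})$ for all $s>0$. By uniform integrability,
\begin{equation}\label{EW}
(N|x|)^{-1}\E W_s(\pi^N)\longrightarrow-\delta_0-\Phi(s).
\end{equation}

Let $k_N$ be the number of weights larger than $s$ collected by $\pi^N$. Cutting the path at these weights gives
\[e^{A(s)k_N+W_s(\pi^N)/s}\le\sum_{k\ge0}e^{A(s)k}\sum_{z_1,\dots,z_{k+1}}Z_{0,z_1}\prod_{i=1}^k\one\{\w_{z_i}>s\}Z_{z_i,z_{i+1}},\]
where the inner sum runs over distinct sites $z_1\le\dots\le z_{k+1}$ in $\Z_+^d$. By \eqref{EZ} and independence, the right side has mean at most $\Sigma(s)\sum_k2^{-k}$, whatever $N$ is. Apply Jensen's inequality, divide by $N|x|$, and use \eqref{EW}. Whenever $A(s)>0$, this gives
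\begin{equation}\label{self}
A(s)\,b(s)\le\delta_0+\Phi(s).
\end{equation}

\emph{Step 3: a bound on $\Phi$.} Integration by parts gives $\Phi\le\mathcal Kb$, where
\[\mathcal Kf(s)=2\int_0^\infty\min(w/s,1)\,f(w)\,\frac{dw}w.\]
For $0<\alpha<1$, the operator $\mathcal K$ maps $s^{-\alpha}$ to a finite multiple of itself. Fix $\e\in(0,1)$ and $\delta_1>\delta_0$, and let
\[v(s)=s^{\e-1}+\delta_1^{1-\e}s^{-\beta\e},\qquad M=\sup_{s>0}\,b(s)/v(s)<\infty.\]
Then $\mathcal Kv\le C_1v$, with $C_1$ depending only on $\e$ and $\beta$. Take $s_0\ge1$ such that $A(s)\ge\max(1,2C_1)$ for $s\ge s_0$. For such $s$, \eqref{self} and $b(s)\le C_0s^{-\beta}$ give
\[b(s)\le\min(\delta_1,C_0s^{-\beta})+\tfrac12Mv(s)\le\bigl(C_0^\e+\tfrac12M\bigr)v(s).\]
For $s\le s_0$ we have $b(s)\le s\le s_0^2v(s)$. Hence $M\le\max(s_0^2,2C_0^\e)$. Letting $\delta_1\searrow\delta_0$, we obtain
\begin{equation}\label{Phi}
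\Phi(s)\le C\bigl(s^{\e-1}+\delta_0^{1-\e}\bigr)\le Cs^\e(\delta_0+1/s)\quad\text{for }s\ge1.
\end{equation}

\emph{Step 4: convex hull approximation.} Let $k=N|x|/r$ and let $y_j$ be the site of $\pi^N$ on level $jr$. Then
\[\exp\Bigl(s^{-1}W_s(\pi^N)+s^{-1}\sum_{j=1}^k\Delta(y_j-y_{j-1})\Bigr)\le\prod_{j=1}^kZ_{y_{j-1},y_j}\,e^{\Delta(y_j-y_{j-1})/s}.\]
There are at most $(r+1)^{dk}$ possible sequences $(y_j)$. For each fixed sequence, the product has mean at most $1$ by \eqref{EZ}. Jensen's inequality and \eqref{EW}, followed by \eqref{Phi} with $s=\sqrt r$, yield
\[\int\Delta\,d\lambda\le r\bigl(\delta_0+\Phi(s)\bigr)+sd\log(r+1)\le Cr^\e\bigl(r\delta_0+\sqrt r\bigr).\]
The measure $\lambda$ lives on level $r$ and has mean $rx/|x|$. By Carath\'eodory's theorem there are $z_0,\dots,z_d\in\Z_+^d$ on level $r$ and $\alpha_i\ge0$ such that
\[x=\sum_i\alpha_iz_i,\qquad\sum_i\alpha_i\Delta(z_i)\le R:=Cr^\e\bigl(\delta(x)+|x|/\sqrt r\bigr).\]
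By subadditivity and $\delta\le\Delta$, the site $x'=x-\sum_i\lfloor\alpha_i\rfloor z_i\in\Z_+^d$ satisfies
\begin{equation}\label{reduce}
|x'|\le(d+1)r,\qquad\delta(x')\le R,\qquad\Delta(x)\le R+\Delta(x').
\end{equation}

\emph{Step 5: iteration.} Fix an integer $J\ge2$ and take $\e=J^{-2}$. Let $x_0=x$, $n=|x|$, and $r_j=\lceil n^{1-j/J}\rceil$. For $j=1,\dots,J$, apply \eqref{reduce} to $x_{j-1}$ with $r=r_j$ to obtain $x_j$, taking $x_j=0$ if $x_{j-1}=0$. Since $|x_{j-1}|/\sqrt{r_j}\le Cn^{1/2+1/J}$, both $\delta(x_j)$ and $\Delta(x_{j-1})-\Delta(x_j)$ are at most
\[Cn^{\e}\bigl(\delta(x_{j-1})+n^{1/2+1/J}\bigr).\]
Also $|x_J|\le d+1$. Hence $\Delta(x)\le C_Jn^{2/J}(\delta(x)+\sqrt n)$, and $J$ is arbitrary.
\end{proof}

\begin{lemma}\label{lm:div}
Under the hypotheses of Theorem \ref{thm:unique}, \eqref{crit} holds for every $m\in\partial g(\D)$.
\end{lemma}

\begin{proof}
Let $m\in\partial g(\xi)$ with $\xi\in\D$, and let $n$ be large. In case (I) put $w=\lfloor n^{1/2}\rfloor$ and $q_*=d+1$. In case (II) put $w=\lfloor n^{3/4}\rfloor$ and $q_*=(3d+1)/2$. Consider the cubes $t\xi+[0,w)^d$, where $t\in[n/2,n]$ is a multiple of $dw$. They are disjoint and together contain at least $cnw^{d-1}\ge cn^{q_*/2}$ sites.

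On these cubes $\delta\le C\sqrt n$. In case (I) this is because $\delta(t\xi+y)\le\delta(y)\le C|y|$. In case (II) it is because $\delta(t\xi+y)=t\,\delta(\xi+y/t)\le C|y|^2/t$.

Suppose \eqref{crit} fails. For each $\e>0$ and all large $n$, Proposition \ref{pr:rate} gives $\Delta\le n^{1/2+\e}$ on the cubes. Convergence of the series then implies $\F(n^{1/2+\e})\le Cn^{-q_*/2}$. So $\w_0$ has finite moments of all orders $q<q_*$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Each set $\partial g(\xi)$ is convex. So Lemma \ref{lm:div} and Proposition \ref{pr:crit} give
\begin{equation}\label{key}
B=B'\text{ in each ergodic component where }m(B),m(B')\in\partial g(\xi)\text{ for a common }\xi\in\D.
\end{equation}
This proves (a).

For (b), take $m\in\partial g(\xi)$. Lemma \ref{lm:weak} gives $B$ with $\E\,m(B)=m$ and $m(B)\in\partial g(\xi)$ almost surely. As in the Yamada--Watanabe argument \cite{Kur}, take two copies of $B$ that are conditionally independent given $\w$. Their joint law with $\w$ is stationary, so they are equal by \eqref{key}. Hence $B$ is a function of $\w$. The functions obtained from any two elements of $\partial g(\xi)$ now live on $\Omega$ and are equal by \eqref{key}. So $\partial g(\xi)$ is a single point and $g$ is differentiable at $\xi$. Call the function $B^\xi$.

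By Lemma \ref{lm:indep} with $u=e_i$ and recovery, the pair formed by $(B^\xi(x,y))_{x,y\ge0}$ and $(\w_x)_{x\cdot e_i\ge0}$ is independent of $(\w_x)_{x\cdot e_i<0}$. Its first member is a function of $\w$, and therefore a function of $(\w_x)_{x\cdot e_i\ge0}$ alone. This holds for every $i$ and the weights are independent, so $B^\xi$ is forward measurable. Part (c) follows from Proposition \ref{pr:crit}.

For (d), let $\xi_n\to\xi$ in $\D\cap\ri\U$. Concavity gives $\nabla g(\xi_n)\to\nabla g(\xi)$. The increments $B^{\xi_n}(x,x+e_i)$ are nonnegative with bounded means, so the laws of $(\w,B^\xi,B^{\xi_n})$ are tight. By Fatou's lemma and Lemma \ref{lm:weak}(b), in any limit law both Busemann functions have mean vector $\nabla g(\xi)$, and so they agree by (a). Thus $B^{\xi_n}(x,x+e_i)\to B^\xi(x,x+e_i)$ in probability. The means converge as well, which gives convergence in $L^1$.
\end{proof}

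\section{Non-uniqueness for critical Bernoulli weights}\label{sec:neg}

Let the weights be Bernoulli$(p)$. Call $x$ \emph{open} if $\w_x=1$ and \emph{closed} otherwise. The \emph{cost} of a path is the number of its closed sites other than the first, and a path is open if it has cost zero. Let $\rho(x,y)$ be the minimal cost of a path from $x$ to $y$, with $\rho(x,y)=\infty$ if there is no path. Write $x\to y$ if $\rho(x,y)=0$. Put
\[\tau(y)=\P(0\to y),\qquad\sigma(y)=\P(\rho(0,y)\le1).\]
Let $\tau_n,\sigma_n$ be the restrictions of these functions to level $n$, and let $\chi_n=\|\tau_n\|_1$. Then $\tau_{n+k}\le\tau_n*\tau_k$.

We use the BK inequality \cite{BK} repeatedly. When two paths share their last site, or a path ends at a closed site, we disregard the state of that site. This increases the corresponding connection probability by a factor of at most $p^{-1}$.

Let $H_k(x)$ be the supremum of the lengths of paths from $x$ with cost at most $k$, and define
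\[V_x=\varlimsup_{k\to\infty}2^{-k}\log H_k(x).\]

\begin{proposition}\label{pr:V}
For each sufficiently large $d$ there is $p\in(0,1)$ such that
\[ce^{-t}\le\P(V_0\ge t)\le Ce^{-t}\quad\text{for all }t\ge0.\]
\end{proposition}

\subsection{Construction of the Busemann functions}

\begin{proof}[Proof of Theorem \ref{thm:counter}, given Proposition \ref{pr:V}]
For $k\ge1$, decomposing by the first step gives $H_k(x)=1+\max_iH_{k-1+\w_{x+e_i}}(x+e_i)$. Hence
\[V_x=\max_i2^{\w_{x+e_i}-1}V_{x+e_i}.\]
By Proposition \ref{pr:V}, $V_x<\infty$ almost surely. By ergodicity, almost surely $V_{x+je_1}>0$ for some $j\ge0$, and then $V_x>0$. So $u(x)=\w_x+\log_2V_x$ is finite, and
\begin{equation}\label{ueq}
u(x)=\w_x-1+\max_iu(x+e_i).
\end{equation}
The weights are integers, so $u^\alpha(x)=\lfloor u(x)+\alpha\rfloor$ solves \eqref{ueq} too. Define
\[B(x,y)=\ell(y-x)+u(x)-u(y),\qquad B^\alpha(x,y)=\ell(y-x)+u^\alpha(x)-u^\alpha(y).\]
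These fields are shift-covariant, additive, and forward measurable, and \eqref{ueq} is the recovery property. Since $u$ is stationary, $B(0,ne_i)/n\to1$ in probability. The increments $B(x,x+e_i)$ are nonnegative, so the ergodic theorem shows that they are integrable with mean $1$. The same holds for $B^\alpha$. By Lemma \ref{lm:weak}(a), $\ed\in\partial g(\xi)$ for some $\xi\in\U$. Symmetry and concavity then give $\ed\in\partial g(\ed/d)$.

By Proposition \ref{pr:V} there is $t_0$ such that $\P(t\le V_0<t+t_0)>0$ for every $t\ge0$. The image of $[t,t+t_0)$ under $\log_2$ has length tending to zero as $t\to\infty$. Therefore the law of $u(0)$ modulo $1$ has full support. By ergodicity, the values $u(x)$ are almost surely dense modulo $1$.

For $0\le\alpha<\alpha'<1$, the field $u^{\alpha'}-u^\alpha$ thus takes both values $0$ and $1$, so $B^\alpha\ne B^{\alpha'}$. This proves (a). For (b), take $\alpha$ uniform on $[0,1)$, independent of $\w$, and fixed by the shifts. For (c), note that $u$ is constant modulo $1$ along every $B$-geodesic.
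\end{proof}

The rest of this section proves Proposition \ref{pr:V}.

\subsection{Mean-field estimates}
The following flattening lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lm:flat}
For each $\e>0$ there are $r\in\mathbb N$ and $c>0$, independent of $d$, with the following property. If $f:\Z^d\to\R_+$ is finitely supported, $\|f\|_1\le2$, and $\|f*f\|_2>\e\|f\|_2$, then $f$ gives mass at least $c$ to some affine subspace of dimension at most $r$.
\end{lemma}

Put $\eta=10^{-7}$, and define the critical density by
\[p_*=\sup\{p\in[0,1]:\chi_n(p)<1\text{ for some }n\}.\]

\begin{lemma}\label{lm:two}
For large $d$ we have $p_*\le1/2$, and at $p=p_*$,
\[1\le\chi_n\le1+\eta,\qquad\|\tau_n\|_2\le C(n+1)^{-10}\quad\text{for all }n\ge0.\]
\end{lemma}

\begin{proof}
Choose $\e\le2^{-10}$ so small that $\kappa=16\sum_{t\ge2}t\,\e^{\lfloor\log_2t\rfloor}$ is at most $\eta/(1+\eta)$. Let $M(p)=\sup_{n\ge0}\chi_n(p)$. We first show that for large $d$ and any $p>0$,
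\begin{equation}\label{boot}
M(p)\le2\quad\Longrightarrow\quad M(p)\le1+\eta.
\end{equation}

Assume $M=M(p)\le2$. In particular $dp=\chi_1\le2$. An affine subspace of dimension $r$ contains at most $r+1$ of the points $x+e_1,\dots,x+e_d$. For $n\ge1$ we have $\tau_n\le\tau_{n-1}*\tau_1$, so $\tau_n$ gives such a subspace mass at most $4(r+1)/d$. For large $d$, Lemma \ref{lm:flat} thus gives $\|\tau_{2n}\|_2\le\e\|\tau_n\|_2$. Since $\|\tau_1\|_2^2\le2p$ and $\|\tau_{n+k}\|_2\le2\|\tau_n\|_2$,
\begin{equation}\label{l2}
\|\tau_n\|_2\le\sqrt{8p}\;\e^{\lfloor\log_2n\rfloor}\quad\text{for }n\ge1.
\end{equation}

The expected number of pairs $(z,y)$ on levels $n$ and $2n$ with $0\to z\to y$ is $\chi_n^2$. Pairs in which $z$ is the only possible choice for $y$ contribute at most $\chi_{2n}$. For any other pair there are two open paths from $0$ to $y$, one through $z$ and one avoiding it. Let $a$ be their last common site below level $n$, and $b$ their first common site above it. By BK, given $a,z,b,y$, this configuration has probability at most
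\[p^{-1}\tau(a)\,\tau(z-a)\,\tau(b-z)\,\tau(b-a)\,\tau(y-b).\]
Summing, and using \eqref{l2} with $\|\tau_i*\tau_j\|_2\le2\sqrt{8p}$, we get
\[\chi_n^2\le\chi_{2n}+M^2p^{-1}\sum_{i,j\ge1}\|\tau_i*\tau_j\|_2\|\tau_{i+j}\|_2\le M+\kappa M^2.\]
Hence $M\le(1-\kappa)^{-1}$, which proves \eqref{boot}.

Let $p'<p_*$. There is $k$ such that $\chi_k<1$ on $[0,p']$. By submultiplicativity, $M=\max_{n<k}\chi_n$ on this interval, so $M$ is continuous there. Since $M(0)=1$, \eqref{boot} gives $M\le1+\eta$ on $[0,p_*)$. Each $\chi_n$ is continuous, so the bound persists at $p_*$. Thus \eqref{l2} holds at $p_*$, and $p_*\le2/d\le1/2$. Finally, $\chi_n(p_*)<1$ would contradict the definition of $p_*$.
\end{proof}

From now on $d$ is large and fixed, $p=p_*$, and constants may depend on $d$.

\begin{lemma}\label{lm:mf}
Let $\theta_n=\P(H_0(0)\ge n)$. For all $n\ge1$,
\[\theta_n\le C/n,\qquad cn\le\|\sigma_n\|_1\le Cn,\qquad\|\sigma_n\|_2\le Cn^{-9}.\]
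\end{lemma}

\begin{proof}
\emph{Pivotal sites.} Let $X_n$ be the number of $y$ on level $n$ with $0\to y$. Let $I_z$ be the number of $y$ on level $n$ for which $z$ is pivotal for $\{0\to y\}$. It does not depend on $\w_z$. Fix $1\le k\le n$, and let $N_y$ count the sites $z$ on level $k$ with $0\to z\to y$. If $N_y=1$, that site is open and pivotal. Since $\one\{N_y=1\}\ge2\cdot\one\{N_y\ge1\}-N_y$,
\begin{equation}\label{piv}
p\sum_{\ell(z)=k}\E I_z\ge2\chi_n-\chi_k\chi_{n-k}\ge\tfrac12.
\end{equation}

\emph{Survival.} Let $J_z$ be the indicator that $0\to z-e_i$ for some $i$, and put
\[\Xi=\sum_{1\le\ell(z)\le n}J_z(\w_z-p).\]
The terms are orthogonal, so $\E\,\Xi^2=(1-p)\sum_{k=1}^n\chi_k\le2n$. Since $J_zI_z=I_z$, \eqref{piv} gives $\E[\Xi X_n]=p(1-p)\sum_z\E I_z\ge n/4$. By Cauchy--Schwarz, $\E X_n^2\ge n/32$.

Three sites reached from $0$ are joined to it by an open tree with two branch points and five branches, some possibly trivial. As in \cite{AN}, BK gives $\E X_n^3\le3(n+1)^22^5\le384n^2$. With $Y=(X_n-n/128)^+$,
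\[\frac n{32}\le\E X_n^2\le\frac n{64}+\E[X_nY]\le\frac n{64}+(\E X_n^3)^{1/2}(\E Y)^{1/2}.\]
So $\E Y\ge(64^2\cdot384)^{-1}\ge2\eta$, and therefore $\E\min(X_n,n/128)\le1-\eta$. If $\theta_k\le\vartheta$ and $n\ge128/\vartheta$, it follows that
\[\theta_{n+k}\le\E\min(1,\vartheta X_n)\le(1-\eta)\vartheta.\]
By induction, $\theta_{k_j}\le(1-\eta)^j$ for some $k_j\le C(1-\eta)^{-j}$. Hence $\theta_n\le C/n$.

\emph{Paths of cost one.} Let $\psi_n=\sum_{k=0}^n\tau_k*\tau_{n-k}$. Splitting a path at its closed site gives $\sigma_n\le p^{-1}\psi_n$. Lemma \ref{lm:two} and Young's inequality give $\|\psi_n\|_1\le Cn$ and $\|\psi_n\|_2\le Cn^{-9}$. This proves the upper bounds.

For the lower bound, let $P_y$ count the closed pivotal sites for $\{0\to y\}$, where $y$ is on level $n$. If $P_y\ge1$, then $\rho(0,y)=1$. By \eqref{piv} and $1-p\ge p$, we have $\sum_y\E P_y\ge n/2$.

Suppose $z\ne z'$ are both counted by $P_y$. Take paths $\pi\ni z$ and $\pi'\ni z'$ from $0$ to $y$, each of cost one. Then $z\notin\pi'$. Let $a$ be the last common site before $z$, and $b$ the first common site after $z$. The site $z'$ lies strictly between $a$ and $b$ on $\pi'$, since otherwise rerouting $\pi$ along $\pi'$ from $a$ to $b$ would give an open path. So BK gives
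\[\sum_y\E[P_y(P_y-1)]\le p^{-3}\sum_{0\le i<j\le n}\chi_i\,\|\psi_{j-i}\|_2^2\,\chi_{n-j}\le Cn.\]
By Cauchy--Schwarz, $\|\sigma_n\|_1\ge(\sum_y\E P_y)^2/\sum_y\E P_y^2\ge cn$.
\end{proof}

\subsection{Doubly exponential growth}
For a finitely supported measure $\mu$ on one level, write $|\mu|$ for its mass and $\En(\mu)=\|\mu*\sigma\|_2^2$ for its energy. Call $\mu\ne0$ \emph{$K$-spread} if $\En(\mu)\le|\mu|^2/K$. Such a measure behaves like $K$ independent starting points. The next lemma says that one unit of cost nearly squares $K$.

\begin{lemma}\label{lm:step}
There are $c_1\in(0,1]$ and $C_1$ with the following property. Let $\lambda\ge1$, $K\ge\lambda^2$, and $n=\lceil K/\lambda\rceil$, and let $\mu$ be $K$-spread. On the level $n$ steps above that of $\mu$, define
\[\mu^{(k)}(y)=\sum_x\mu(x)\one\{\rho(x,y)\le k\},\qquad k=0,1.\]
With probability at least $1-C_1/\lambda$, we have $\mu^{(0)}\ne0$ and $\mu^{(1)}$ is $(c_1K^2/\lambda^2)$-spread.
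\end{lemma}

\begin{proof}
Take paths of cost at most one from $x$ to $y$ and from $x'$ to $y'$. If they meet, let $z$ and $z'$ be their first and last common sites, and let both use the cheaper of the two segments from $z$ to $z'$. If this segment has cost one, then the two final segments are open. By BK,
\begin{equation}\label{pair}
\begin{aligned}
&\P\bigl(\rho(x,y)\le1,\ \rho(x',y')\le1\bigr)\\
&\qquad\le\sigma(y-x)\sigma(y'-x')+p^{-1}\sum_{z,z'}\sigma(z-x)\sigma(z-x')\,\Gamma(z,z',y,y'),
\end{aligned}
\end{equation}
where
\[\Gamma(z,z',y,y')=\tau(z'-z)\sigma(y-z')\sigma(y'-z')+\sigma(z'-z)\tau(y-z')\tau(y'-z').\]
For fixed $z$, the sum of $\Gamma$ over $z',y,y'$ is at most $Cn^3$, by Lemmas \ref{lm:two} and \ref{lm:mf}. For open paths the same argument applies with $\tau$ in place of $\sigma$ throughout, and the corresponding sum is at most $Cn$. Multiply by $\mu(x)\mu(x')$ and sum to obtain
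\[\E|\mu^{(0)}|\ge|\mu|,\quad\Var|\mu^{(0)}|\le Cn\,\En(\mu),\qquad\E|\mu^{(1)}|\ge cn|\mu|,\quad\Var|\mu^{(1)}|\le Cn^3\En(\mu).\]
Since $n/K\le2/\lambda$, Chebyshev's inequality gives $\mu^{(0)}\ne0$ and $|\mu^{(1)}|\ge cn|\mu|/2$, except on an event of probability $C/\lambda$.

For the energy, Young's inequality and Lemma \ref{lm:mf} give $\|\sigma_s*\sigma_t\|_2\le C(1+s+t)^{-8}$. Hence $\|\sigma_s*\sigma\|_2^2\le C(1+s)^{-15}$. Multiply \eqref{pair} by $\mu(x)\mu(x')\sum_v\sigma(v-y)\sigma(v-y')$, bound $\tau$ by $\sigma$, and sum. Writing $s$ for the number of steps from $z'$ to $y$, we get
\[\E\,\En(\mu^{(1)})\le|\mu|^2\|\sigma_n*\sigma\|_2^2+C\En(\mu)\sum_{s=0}^n\|\sigma_{n-s}\|_1\|\sigma_s*\sigma\|_2^2\le C|\mu|^2\Bigl(\frac1n+\frac nK\Bigr).\]
Since $n\ge\lambda$, this is at most $C|\mu|^2/\lambda$. So $\En(\mu^{(1)})\le|\mu|^2$ except on an event of probability $C/\lambda$. Outside both exceptional events, $|\mu^{(1)}|^2/\En(\mu^{(1)})\ge c^2n^2/4$.
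\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:V}]
Put $R=e^t$.

\emph{Lower bound.} Let $\lambda_k=2^k\max(1,4C_1)$ and $K_k=4c_1^{-1}\lambda_k^2R^{2^k}$. Then
\[K_k\ge\lambda_k^2,\qquad K_{k+1}=c_1K_k^2/\lambda_k^2,\qquad\sum_{k\ge0}C_1/\lambda_k\le\tfrac12.\]
Since $\sigma\in\ell^2(\Z^d)$, its inner products with distant translates tend to zero. So the counting measure on $N$ sufficiently separated sites of level $0$ has energy at most $2N\|\sigma\|_2^2$. We may thus choose such a measure $\mu_0$ that is $K_0$-spread, with $N\le CR$.

Apply Lemma \ref{lm:step} successively with parameters $(K_k,\lambda_k)$, setting $\mu_{k+1}=\mu_k^{(1)}$. The steps use disjoint sets of levels, so with probability at least $1/2$ they all succeed. Every site in the support of $\mu_k$ is reached at cost at most $k$ from one of the $N$ initial sites. Since $\mu_k^{(0)}\ne0$, one of these paths can be extended by at least $K_k/\lambda_k\ge R^{2^k}$ steps at no cost. Some initial site $x$ works for infinitely many $k$, and then $V_x\ge t$. Hence $N\,\P(V_0\ge t)\ge1/2$.

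\emph{Upper bound.} We may assume $R\ge8/p$. Let $n_j=\lfloor pR^{2^j}/4\rfloor$. Let $E_j$ be the event that there are sites $0=a_0,a_1,\dots,a_j$ with the following two properties. For each $i<j$, the site $a_i$ is joined to $a_{i+1}$ by a path of between $1$ and $n_i$ steps whose interior sites are open. And an open path of length $n_j$ starts at $a_j$. By independence and Lemmas \ref{lm:two} and \ref{lm:mf},
\[\P(E_j)\le\theta_{n_j}\prod_{i<j}\frac{2n_i}p\le CR^{-2^j}\cdot2^{-j}R^{2^j-1}=C2^{-j}/R.\]
Suppose no $E_j$ occurs. By induction on $j$, every infinite path from $0$ reaches cost $j+1$ within $n_j$ steps of first reaching cost $j$. Hence $H_k(0)\le n_0+\dots+n_k\le(k+1)R^{2^k}$ for all $k$, and $V_0\le t$. Thus $\P(V_0>t)\le Ce^{-t}$, which gives the claim.
\end{proof}

\appendix
\section{Technical lemmas}\label{app}

\subsection{Mean vectors and weak existence}

\begin{proof}[Proof of Lemma \ref{lm:weak}]
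(a) We may assume ergodicity. For $x\in\Z^d_+$, $B(0,nx)/n$ converges almost surely and in $L^1$. The limit is invariant under every $T_y$, because
\[B(y,y+nx)-B(0,nx)=B(nx,nx+y)-B(0,y)\]
is tight. So the limit is $m(B)\cdot x$. Since $B\ge L$, we get $m(B)\cdot\zeta\ge g(\zeta)$ on $\R_+^d$.

Let $x_n$ be the site of $\gamma^0$ on level $n$, and pass to a subsequence with $x_n/n\to\xi'\in\U$. Then $B(0,x_n)/n=L_{0,x_n}/n\to g(\xi')$. The function $B(0,\cdot)$ is nondecreasing. So $g(\xi')\ge m(B)\cdot\zeta$ for each rational $\zeta$ with $0\le\zeta\le(1-\e)\xi'$ for some $\e>0$. Hence $m(B)\in\partial g(\xi')$.

(b) By (a), $m(B)\cdot\xi\ge g(\xi)$, while $\E\,m(B)\cdot\xi\le m\cdot\xi=g(\xi)$. So equality holds in both. Since $\xi$ has positive coordinates, $\E\,m(B)=m$.

(c) For $\ell(x)\le n$, let $U_n(x)=\max\{L_{x,y}-m\cdot y:y\ge x,\ \ell(y)=n\}$. Put $f_n=\E U_n(0)$, so that $f_n/n\to0$ by \eqref{shape}. Let $b_n(x,i)=U_n(x)-U_n(x+e_i)$ if $\ell(x)<n$, and $b_n(x,i)=0$ otherwise. Below level $n$ we have $\min_ib_n(x,i)=\w_x\ge0$. For $n\ge1$, $\E b_n(0,i)=m\cdot e_i+f_n-f_{n-1}$.

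Average the laws of $(\w,b_n)$ over $1\le n\le N$. A fixed shift changes this average by $O(1/N)$ in total variation, and the mean of the $(0,i)$ coordinate tends to $m\cdot e_i$. So the averages are tight and any limit is stationary. Additivity and recovery pass to the limit, which therefore defines a generalized Busemann function. Fatou's lemma gives $\E\,m(B)\le m$. Now apply (b).
\end{proof}

\subsection{The exponential inequality}

\begin{proof}[Proof of Lemma \ref{lm:prod}]
Let $\varphi$ be convex, nondecreasing, and $1$-Lipschitz on $\R_+$, with $\varphi(0)=0$. For $w>0$ put $\alpha=\varphi(w)/w\in[0,1]$. By convexity and $\log(1+w)\le w$,
\[e^{\varphi(\log(1+w))}\le(1+w)^\alpha\le1+\alpha w=1+\varphi(w).\]
Hence $\E e^{\varphi(\log(1+X))}\le e^{\E\varphi(X)}$ for any integrable $X\ge0$. This inequality is unchanged when a constant is added to $\varphi$.

Let $f(x)=\max_{\pi\in\Pi}\sum_{v\in\pi}x_v$ and $Y_v=\log(1+X_v)$. Put
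\[G_k=\E\bigl[f(Y_1,\dots,Y_k,X_{k+1},\dots,X_N)\bigm|X_1,\dots,X_k\bigr].\]
In each coordinate $f$ is convex, nondecreasing, and $1$-Lipschitz, and averaging over other coordinates preserves these properties. So $\E[e^{G_k}\mid X_1,\dots,X_{k-1}]\le e^{G_{k-1}}$. Thus $\E e^{G_N}\le e^{G_0}$, which is the claim.
\end{proof}

\subsection{Flattening}
We use two results on finite sets $A\subset\Z^d$, found in \cite{TV}.
\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers theorem.} If $\|\one_A*\one_A\|_2^2\ge c|A|^3$, then there is $A'\subset A$ with $|A'|\ge c'|A|$ and $|A'+A'|\le C'|A'|$. The constants $c',C'$ depend only on $c$.
\item \emph{Freiman's lemma.} If the affine hull of $A$ has dimension $r$, then $|A+A|\ge(r+1)|A|-r(r+1)/2$. Since $|A|>r$, this is at least $(r+1)|A|/2$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lm:flat}]
Constants here depend only on $\e$. Put $N=\|f\|_2^{-2}$, $K=16/\e$, and
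\[A=\{x:(K^2N)^{-1}\le f(x)\le K/N\}.\]
Then $|A|\le2K^2N$. Write $f=f\one_A+f_++f_-$, where $f_+$ and $f_-$ are the parts of $f$ above and below this range. We have $\|f_+\|_1\le1/K$ and $\|f_-\|_2\le\sqrt2\,\|f\|_2/K$. Young's inequality gives
\[2\|f*(f_++f_-)\|_2\le8\|f\|_2/K=\tfrac\e2\|f\|_2.\]
Therefore $(K/N)^2\|\one_A*\one_A\|_2\ge\frac\e2N^{-1/2}$, so that
\[|A|^3\ge\|\one_A*\one_A\|_2^2\ge cN^3\ge c|A|^3.\]
The Balog--Szemer\'edi--Gowers theorem gives $A'\subset A$ with $|A'|\ge cN$ and $|A'+A'|\le C|A'|$. By Freiman's lemma, the affine hull of $A'$ has dimension at most $2C$. Its $f$-mass is at least $|A'|/(K^2N)\ge c$.
\end{proof}

\end{document}
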